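\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zn}{\Z/n}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\gP}{\mathfrak{P}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Un}{\mathrm{U}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
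\newtheorem{corollary}{Corollary}
\newtheorem*{thm}{Theorem}

\begin{document}

\title[Non-residually finite extensions in rank one]{Non-residually finite extensions of quaternionic and octonionic hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Hill proved that an infinite arithmetic subgroup of a simple, simply connected group with finite congruence kernel has a finite extension which is not residually finite. We prove the same for every lattice $\Gamma$ in $\Sp(m,1)$, $m\ge 2$, or in $F_{4(-20)}$, with no hypothesis on the congruence kernel. More precisely, every finite abelian group $A$ is the finite residual of a central extension by $A$ of a subgroup of finite index in $\Gamma$. When $\Gamma$ is cocompact and $A\neq 0$, these extensions are hyperbolic groups which are not virtually torsion-free. The congruence subgroup property is replaced by the Galois action on a configuration of twenty complex ball quotients, glued in the pattern of an icosahedron.
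\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{finite residual} of a group is the intersection of its subgroups of finite index, and the group is residually finite when this intersection is trivial. Finitely generated linear groups have this property. It can however be lost in a \emph{finite extension}, by which we always mean an extension with finite kernel. The classical example is due to Deligne \cite{deligne-ext}: for $g\geq2$, the preimage of $\Sp_{2g}(\Z)$ in a connected cover of $\Sp_{2g}(\R)$ of degree at least $3$ is not residually finite.

\subsection{}
Deligne's argument needs a Lie group with a large enough fundamental group, and it needs the congruence subgroup property. Hill removed the first requirement.

\begin{thm}[{\cite[Theorem 1]{hill}}]
Let $G/\Q$ be simple and simply connected, with $G(\R)$ non-compact. If the congruence kernel of $G$ is finite, then every arithmetic subgroup of $G$ has an extension by a finite abelian group which is not residually finite.
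\end{thm}

The hypothesis cannot simply be deleted, as $\SL_2(\Z)$ shows. In its original form, Serre's conjecture predicts that it fails for every group of real rank one. Several known results in rank one also point towards residual finiteness. For example, Stover--Toledo and Hill showed that the analogues of Deligne's extensions are residually finite for many lattices in $\SU(m,1)$; see \cite{stover-toledo}, \cite{hill-picard} and the survey \cite{stover}.

\subsection{}
We show that Hill's conclusion holds unconditionally in the rank one groups with Kazhdan's property (T).

\begin{theorem}\label{thm-main}
Let $\Gamma$ be a lattice in $\Sp(m,1)$ with $m\ge2$, or in $F_{4(-20)}$. For every prime $l$ there is an extension
\[
 1\to A\to\tilde\Gamma\to\Gamma\to1,
\]
with $A$ a finite elementary abelian $l$-group, such that $\tilde\Gamma$ is not residually finite.
\end{theorem}

The lattice need not be cocompact. The range of $m$ is best possible. Indeed, a cocompact arithmetic lattice in $\Sp(1,1)\cong\mathrm{Spin}(4,1)$ is virtually cubulated \cite{bhw}, so all its finite extensions are residually finite by \cite{agol}.

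\subsection{}
Hill observed that if finite extensions of a rank one arithmetic lattice are residually finite, then its congruence kernel is infinite. For cocompact lattices the premise would have followed from residual finiteness of all hyperbolic groups. A torsion-free hyperbolic group which is not residually finite has since been constructed by OpenAI \cite{openai}, by quite different methods; see also \cite{sandhu-thom}. That construction does not address extensions of lattices. Theorem~\ref{thm-main} shows that the premise is false for every lattice in $\Sp(m,1)$, $m\geq 2$, and in $F_{4(-20)}$. We also obtain the following.

\begin{corollary}
Let $X$ be a quaternionic hyperbolic space of quaternionic dimension at least $2$, or the octonionic hyperbolic plane. There is a group acting properly and cocompactly by isometries on $X$ which is not virtually torsion-free. In particular, neither residual finiteness nor virtual torsion-freeness is a quasi-isometry invariant of hyperbolic groups.
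\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm-main} to a torsion-free cocompact lattice $\Gamma$. A torsion-free subgroup of finite index in $\tilde\Gamma$ would embed in $\Gamma$, and this would make $\tilde\Gamma$ residually finite. The groups $\Gamma$ and $\tilde\Gamma$ are both quasi-isometric to $X$.
\end{proof}

\subsection{}
The proof starts from Hill's idea. The group $H^3(\Gamma,\Zn)$ is finite, whereas the congruence quotients of $\Gamma$ carry infinitely many classes of degree $3$. It is enough to show that infinitely many of these survive in the profinite completion $\hat\Gamma$. This is where Hill uses the congruence kernel.

We prove survival directly. A quaternionic hyperbolic manifold is not an algebraic variety, but it receives maps from many complex ball quotients. We glue twenty of these into a simplicial variety over a number field, which contains an essential $2$-sphere. Integrating a class of degree $3$ over this sphere gives a character of the Galois group. The character is trivial if the class dies in $\hat\Gamma$. On the other hand, complex multiplication shows that the class attached to a suitable prime $p$ contributes ramification at $p$.

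Some of the ingredients come from elsewhere. The degree $3$ classes are a variant of Quillen's \cite{quillen}. Pappas \cite{pappas} obtained Galois cohomology classes by integrating degree $3$ classes over curves. The idea of computing a Galois action at CM points with cyclotomic automorphisms is taken from Feng, Galatius and Venkatesh \cite{fgv}. The balls that we glue are horizontal submanifolds of the twistor space, which appear in the work of Carlson and Toledo \cite{ct}.

\section{Statement of results}

The central version of Theorem~\ref{thm-main} is as follows.

\begin{theorem}\label{thm-central}
Let $\Gamma$ be as in Theorem~\ref{thm-main} and let $A$ be any finite abelian group. There is a subgroup $\Upsilon$ of finite index in $\Gamma$ and a central extension
\[
 1\to A\to\tilde\Upsilon\to\Upsilon\to1
\]
whose finite residual is exactly $A$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
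We argue as in \cite[\S2]{hill}. Take $\tilde\Upsilon$ from Theorem~\ref{thm-central}, with kernel $\Z/l$. By Shapiro's lemma it corresponds to an extension $\tilde\Gamma$ of $\Gamma$ by $A=\mathrm{ind}_\Upsilon^\Gamma(\Z/l)$, and the preimage of $\Upsilon$ in $\tilde\Gamma$ maps onto $\tilde\Upsilon$ over $\Upsilon$. If $\tilde\Gamma$ were residually finite, some subgroup of finite index in this preimage would meet $A$ trivially. Its image in $\tilde\Upsilon$ would have finite index and meet $\Z/l$ trivially, which is impossible.
\end{proof}

\subsection{Refinements of Theorem~\ref{thm-central}}
For a group $\Delta$ and a finite abelian group $A$, put
\[
 \bar H^i(\Delta,A)=\varinjlim_\Upsilon H^i(\Upsilon,A),
\]
the limit being over the subgroups of finite index in $\Delta$. These groups are contravariant in $\Delta$, and do not change when $\Delta$ is replaced by a subgroup of finite index.

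The lattices of Theorem~\ref{thm-main} are arithmetic \cite{corlette,gs}. Thus we fix a totally real number field $k\subset\R$, and call the given embedding $v_0$. Up to commensurability, $\Gamma$ is an arithmetic subgroup of a simply connected group $G/k$ which is $\Sp(m,1)$ or $F_{4(-20)}$ at $v_0$, and compact at the other real places.

\begin{theorem}\label{thm-limit}
Let $G$ be as above, let $\Gamma\subset G(k)$ be arithmetic, and let $\Gamma^S\subset G(k)$ be $S$-arithmetic for a finite set of primes $S$. For all positive integers $n$ and $r$, the group $\bar H^2(\Gamma,\Zn)^{\Gamma^S}$ contains a copy of $(\Zn)^r$.
\end{theorem}

Consequently Theorems 1--4 of \cite{hill} remain true when the hypothesis ``the congruence kernel is finite'' is weakened to ``the congruence kernel is finite, or $G(\R)$ has rank one and property (T)''. We make no claim about lattices in $\SU(m,1)$, or about the $l$-adic groups $\bar H^2(\Z_l)$ which are also studied in \cite{hill}.

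\begin{proof}[Proof of Theorem~\ref{thm-central}]
A homomorphism to a finite group vanishes on a subgroup of finite index, so $\bar H^1=0$. Hence $\bar H^2(\Delta,-)$ is left exact, and
\begin{equation}\label{eq-torsion}
 \bar H^2(\Delta,\Zn)=\bar H^2(\Delta,\Z/n')[n]\qquad\text{whenever } n\mid n'.
\end{equation}
Suppose $nA=0$, and put $A^\vee=\Hom(A,\Zn)$. Splitting $A$ into cyclic factors and using \eqref{eq-torsion}, we get
\[
 \bar H^2(\Gamma,A)=\Hom\big(A^\vee,\bar H^2(\Gamma,\Zn)\big).
\]
By Theorem~\ref{thm-limit}, the right side contains an injective homomorphism. Represent it by a central extension $\tilde\Upsilon$.

Suppose a subgroup $\Psi$ of finite index in $\tilde\Upsilon$ does not contain $A$. Choose $0\ne\chi\in A^\vee$ vanishing on $\Psi\cap A$. The pushout of $\tilde\Upsilon$ by $\chi$ splits over the image of $\Psi$, which contradicts injectivity. So the finite residual contains $A$. It equals $A$ because $\Upsilon$ is residually finite.
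\end{proof}

\subsection{Linear groups containing a lattice of $\Sp(2,1)$}
From now on $D$ is a totally definite quaternion algebra over $k$. We let $V$ be a right $D$-vector space of dimension $3$, with a hermitian form $\Phi$ which has signature $(2,1)$ at $v_0$ and is positive definite at the other real places. Hermitian forms are conjugate-linear in the first variable. The unitary group $\Un(V)$ is a $k$-form of $\Sp_6$.

\begin{theorem}\label{thm-linear}
Let $\rho:\Un(V)\to\GL_N$ be a non-trivial homomorphism of algebraic groups over $k$, and let $q$ be a positive integer. Let $\Delta$ be any subgroup of $\GL_N(\cO_k[1/q])$ containing the image of an arithmetic subgroup of $\Un(V)$. For all positive integers $n$ and $r$, the group $\bar H^2(\Delta,\Zn)$ contains a copy of $(\Zn)^r$ which is fixed pointwise by the commensurator of $\Delta$ in $\GL_N(\cO_k[1/q])$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm-limit}]
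Embed $G$ in $\GL_N$, and choose $q$ so that $\Gamma$ and $\Gamma^S$ lie in $\GL_N(\cO_k[1/q])$. We only need a non-trivial $k$-homomorphism $\Un(V)\to G$ for some $V$.

In type $C$, the group $G$ is the unitary group of a hermitian form over a totally definite $D$. After scaling, the form has signature $(m,1)$ at $v_0$ and is positive definite elsewhere. Let $V$ be spanned by three members of an orthogonal basis, one of them negative at $v_0$.

In type $F_4$, the group $G$ is the automorphism group of an Albert algebra. Over a number field this algebra is reduced, so it is $H_3(O,\gamma)$ for an octonion algebra $O$ and a diagonal ternary form $\gamma$; see \cite{sv}. The conditions at the real places say that $O$ is totally definite and that $\gamma$ is indefinite exactly at $v_0$. Choose a quaternion subalgebra $D\subset O$, and let $V=D^3$ with a suitable multiple of $\gamma$. The stabilizer of $H_3(D,\gamma)$ in $G$ has type $A_1\times C_3$, and $\Un(V)$ is the simply connected cover of its $C_3$ factor.
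\end{proof}

Theorem~\ref{thm-linear} is proved in Section~\ref{sec-linear}, assuming the survival of the degree $3$ classes (Theorem~\ref{thm-survival}). That result is proved in Section~\ref{sec-survival}, using a configuration built in Section~\ref{sec-config}.

\section{Background material}

\subsection{Hill's exact sequence}
Cohomology of profinite groups is always continuous cohomology. Take the direct limit of the Hochschild--Serre spectral sequences of the normal subgroups of finite index in $\Delta$. This gives a spectral sequence $H^i(\hat\Delta,\bar H^j(\Delta,A))\Rightarrow H^{i+j}(\Delta,A)$. Its row $j=1$ is zero. As in \cite[\S4]{hill} we obtain an exact sequence, natural in $\Delta$:
\begin{equation}\label{eq-hill}
 \bar H^2(\Delta,A)^\Delta\xrightarrow{d_3}H^3(\hat\Delta,A)\to H^3(\Delta,A).
\end{equation}

\subsection{A characteristic class of degree three}
Let $p\ge5$ be a prime with $p\equiv1\bmod n$. Fix an embedding $\bar{\mathbb F}_p^\times\subset\C^\times$. It determines an isomorphism $\log:\Fp^\times\to\Z/(p-1)$. For a character $\chi:Q\to\Fp^\times$ of a finite or profinite group, define
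\[
 x(\chi)=\log\chi\bmod n\ \in H^1(Q,\Zn),\qquad
 y(\chi)=c_1(\chi)\bmod n\ \in H^2(Q,\Zn).
\]
Here $c_1(\chi)\in H^2(Q,\Z)$ is the coboundary of $(\log\chi)/(p-1)\in H^1(Q,\Q/\Z)$. Both $x$ and $y$ are additive in $\chi$. If $\delta:H^i(Q,\Zn)\to H^{i+1}(Q,\Z)$ is the Bockstein map, then $\delta x(\chi)=\frac{p-1}{n}c_1(\chi)$.

A representation $R$ of a finite group $Q$ over $\Fp$ has a Brauer lift $\tilde R$. This is the virtual complex representation whose character is the sum of the lifted eigenvalues; see \cite{quillen}. Put
\[
 s(R)=c_1(\tilde R)^2-2c_2(\tilde R)\ \in H^4(Q,\Z).
\]
This class is additive in $R$.

\begin{lemma}\label{lem-class}
There are classes $e\in H^3(\GL_N(\Fp),\Zn)$, for $N\geq 1$, whose pullbacks $e(R)$ along representations $R$ have the following properties.
\begin{enumerate}
\item $\delta e(R)=\frac{2(p^2-1)}{n}s(R)$.
\item If $R$ is an extension of $R'$ by a trivial representation, or of a trivial representation by $R'$, then $e(R)=e(R')$.
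\item If $R$ is a direct sum of characters $\chi_j$, then $e(R)=4\sum_jx(\chi_j)y(\chi_j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Adams operation $\psi^p$ fixes $\tilde R$ and multiplies $c_1^2-2c_2$ by $p^2$. Hence $(p^2-1)s(R)=0$. The group $\SL_N(\Fp)$ is perfect with trivial Schur multiplier \cite{steinberg}, and $\Fp^\times$ is cyclic, so $H^3(\GL_N(\Fp),\Z)=0$. There is therefore a unique class $e'$ with $\delta e'=\frac{p^2-1}{n}s(\Fp^N)$. Put $e=2e'$. Then (1) holds.

By uniqueness, $e$ is compatible with the inclusions $\GL_{N'}\subset\GL_N$. The universal group in (2) is a semidirect product of $\GL_{N'}(\Fp)$ with a normal $p$-group. Restriction from it to $\GL_{N'}(\Fp)$ is an isomorphism on cohomology with coefficients in $\Zn$, and (2) follows.

For (3), let $Q$ be the diagonal subgroup and $\chi_j$ its coordinates. Since $p+1\equiv2\bmod n$, the class $e'|_Q-2\sum x(\chi_j)y(\chi_j)$ is killed by $\delta$. It is also invariant under the symmetric group $S_N$. As an $S_N$-module,
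\[
 \ker\delta=H^3(Q,\Z)/n=\Hom(\textstyle\bigwedge^2Q,\Q/\Z)/n\cong\bigwedge^2(\Zn)^N.
\]
The transposition $(i\,j)$ negates the $(i,j)$ coordinate, so the invariants are killed by $2$.
\end{proof}

\subsection{Diagrams of varieties}\label{sec-diagrams}
Let $F\subset\C$ be a number field, with absolute Galois group $\Gal_F$. A functor $i\mapsto X_i$ from a finite category to $F$-varieties defines a simplicial scheme $Y$ with
\[
 Y_r=\coprod_{i_0\to\cdots\to i_r}X_{i_0}.
\]
We write $Y(\C)$ for the geometric realization of its complex points, which is the homotopy colimit of the spaces $X_i(\C)$. A finite \'etale cover of $Y$ is a family of finite \'etale covers of the $X_i$, with compatible cartesian maps over the arrows. A local system $\cM$ of $\Fp$-vector spaces of rank $N$ on $Y$ is equivalent to a $\GL_N(\Fp)$-torsor. It therefore has a class $e(\cM)$ in the \'etale cohomology group $H^3(Y,\Zn)$, and Lemma~\ref{lem-class}(2) applies to these classes.

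We use three standard facts; see \cite[\S\S5--6]{hodge3} and \cite{friedlander} for the formalism. The coefficients are $\Zn$.

\begin{itemize}
\item[(D1)] The group $H^j(Y_{\bar F})$ is finite and equal to $H^j(Y(\C))$. This follows from the same statement for each $Y_r$.

\item[(D2)] There is a spectral sequence $H^i(\Gal_F,H^j(Y_{\bar F}))\Rightarrow H^{i+j}(Y)$. Suppose $\Gal_F$ acts trivially on $H^2(Y_{\bar F})$. Then a class $\beta\in H^3(Y)$ which vanishes on $Y_{\bar F}$ has an image
\[
 \theta(\beta)\in E_\infty^{1,2}\subset E_2^{1,2}=\Hom\big(\Gal_F,H^2(Y(\C))\big),
\]
and this is natural in $Y$.

\item[(D3)] Suppose $Y(\C)$ is connected, with fundamental group $\Lambda$. The finite \'etale covers of $Y$ are classified by a profinite group $\Pi$, and there is an exact sequence
\[
 1\to\hat\Lambda\to\Pi\to\Gal_F\to1.
\]
As for a single variety, this follows from the Riemann existence theorem and Galois descent. A cover of $Y_{\bar F}$ involves only finitely many varieties and morphisms, so it is defined over a finite extension of $F$.
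\end{itemize}

\begin{lemma}\label{lem-sphere}
Assume the hypotheses of (D2) and (D3). Let $\beta\in H^3(Y)$ be the image of a class $\beta'\in H^3(\Pi)$ which vanishes on $\hat\Lambda$. Then for every $\sigma\in\Gal_F$, the class $\theta(\beta)(\sigma)$ pulls back to zero under every map $S^2\to Y(\C)$.
\end{lemma}

\begin{proof}
The morphism from the \'etale topos of $Y$ to the classifying topos of $\Pi$ lies over $\Gal_F$. So the Hochschild--Serre spectral sequence of (D3) maps to the spectral sequence of (D2). Since $\beta'$ vanishes on $\hat\Lambda$, the class $\theta(\beta)$ comes from $H^1(\Gal_F,H^2(\hat\Lambda))$. There are no non-zero $1$-coboundaries with values in the trivial module $H^2(Y(\C))$. Hence $\theta(\beta)(\sigma)$ lies in the image of $H^2(\hat\Lambda)$, and so vanishes on a finite cover of $Y(\C)$. Every map from $S^2$ lifts to this cover.
\end{proof}

\subsection{Unitary Shimura varieties}\label{sec-shimura}
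Fix a maximal subfield $E\subset D$ and an embedding $E\subset\C$ extending $v_0$. The field $E$ is a CM extension of $k$. Call a hermitian space $W$ over $E$ \emph{admissible} if it has signature $(\dim W-1,1)$ at $v_0$ and is positive definite at the other real places. We allow $\dim W=1$.

Put $G_W=\mathrm{Res}_{k/\Q}\Un(W)$, and let $\B_W$ be the ball of negative lines in $W\otimes_E\C$. For $L\in\B_W$ and $z\in\C^\times$, let $h_L(z)\in G_W(\R)$ act by $z/\bar z$ on $L$, and trivially on $L^\perp$ and at the other real places. This makes $(G_W,\B_W)$ a Shimura datum of abelian type, with reflex field contained in $E$. An isometric embedding of admissible spaces gives a morphism of Shimura data, by extending automorphisms by the identity on the orthogonal complement.

We need the following parts of the theory of canonical models \cite{deligne-travaux,deligne-corvallis}; see also \cite[\S\S12--14]{milne}.

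\begin{itemize}
\item[(S1)] The tower $\Sh(G_W,\B_W)$, with its action of $G_W(\Af)$, has a canonical model over $E$. The morphisms just described are defined over $E$.

\item[(S2)] Suppose $h_L$ factors through a $\Q$-torus $\cT\subset G_W$, and that the associated cocharacter $\mu$ of $\cT$ is defined over a number field $F\supset E$. If $\sigma\in\Gal_F$ corresponds under class field theory to an id\`ele with finite part $t$, then
\[
 \sigma[L,1]=\big[L,N_{F/\Q}\,\mu(t)^{\pm1}\big].
\]
The sign depends on conventions and will not matter.
\end{itemize}

\section{Proof of Theorem~\ref{thm-linear}}\label{sec-linear}

If $R$ is a finite-dimensional $\Q$-vector space, we write $R_p$ for the reduction modulo $p$ of a lattice in $R$. Changing the lattice affects only finitely many $p$. A finitely generated group acting on $R$ acts on $R_p$ for almost all $p$. In particular this applies to $V$, regarded as a $\Q$-vector space.

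The next result is our substitute for finiteness of the congruence kernel.

\begin{theorem}\label{thm-survival}
Let $\Gamma_0$ be a congruence subgroup of $\Un(V)$ and let $n\ge2$. There is an infinite set $\cP$ of primes $p\equiv1\bmod n$, all completely split in $k$, and a subgroup $\cA$ of finite index in $\bigoplus_{p\in\cP}\Zn$, with the following property. If $a\in\cA$ and
\[
 \sum_pa_p\,e(V_p)=0\quad\text{in }H^3(\hat\Gamma_0,\Zn),
\]
then $16a=0$.
\end{theorem}

We are free to remove finitely many primes from $\cP$. Let $R=k^N$ be the space of $\rho$, regarded as a $\Q$-vector space.

\begin{lemma}\label{lem-dynkin}
There is a positive integer $d$, depending only on $\rho$, such that $2e(R_p)=d\,e(V_p)$ in $H^3(\hat\Gamma_0,\Zn)$ for almost all $p\in\cP$.
\end{lemma}

\begin{proof}
For almost all $p\in\cP$, both representations factor through $Q=\prod_{\mathfrak p\mid p}\Sp_6(\Fp)$. Each is a direct sum of algebraic representations of the factors, with the same weights as in characteristic zero. By \cite{steinberg}, $H^2(Q,\Z)=H^3(Q,\Z)=0$.

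The character of $\rho$ is an integer polynomial in the exterior powers of the standard representation $\mathrm{St}$ of $\Sp_6$. The same polynomial relates the Brauer lifts. For virtual representations with $c_1=0$, the additive class $s=c_1^2-2c_2$ satisfies
\[
 s(U\otimes U')=\dim U'\cdot s(U)+\dim U\cdot s(U'),
\]
and $s(\lambda^iU)$ is an integer multiple of $s(U)$, the integer depending only on $i$ and $\dim U$. Thus $s(\rho)=d\,s(\mathrm{St})$ on each factor, with $d$ independent of $p$. The same identities on the compact form of $\Sp_6$ show that the sum of the squares of the weights of $\rho$ is $d$ times the corresponding sum for $\mathrm{St}$. So $d>0$.

Over $\bar k$, the representation $V$ is the sum of two copies of $\mathrm{St}$. Therefore $2s(R_p)=d\,s(V_p)$ on $Q$. The result follows from Lemma~\ref{lem-class}(1), since $\delta$ is injective on $H^3(Q,\Zn)$.
\end{proof}

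\begin{proof}[Proof of Theorem~\ref{thm-linear}]
Choose a congruence subgroup $\Gamma_0$ with $\rho(\Gamma_0)\subset\GL_N(\cO_k)$. Then $\Delta$ contains the image of a subgroup of finite index in $\Gamma_0$. Apply Theorem~\ref{thm-survival} with $n'=16dn$ in place of $n$. Discard the primes dividing $q$ and those excluded by Lemma~\ref{lem-dynkin}.

Put $\Sigma=\GL_N(\cO_k[1/q])$. For $a\in\cA$ let
\[
 \beta_a=\sum_p a_p\,e(R_p)\ \in H^3(\hat\Sigma,\Z/n').
\]
The group $H^3(\Sigma,\Z/n')$ is finite \cite{borel-serre}. So the elements $a\in\cA$ for which $\beta_a$ vanishes on $\Sigma$ form a subgroup $\cA'$ of finite index in $\bigoplus_{\cP}\Z/n'$. Infinitely many standard basis vectors lie in one coset of $\cA'$. The differences of $r$ disjoint pairs of them generate a subgroup $\cA''\cong(\Z/n')^r$ of $\cA'$.

Since $\cA''$ is free over $\Z/n'$, the sequence \eqref{eq-hill} gives a homomorphism
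\[
 \alpha:\cA''\to\bar H^2(\Sigma,\Z/n')^\Sigma,\qquad d_3\alpha(a)=\beta_a.
\]
Suppose $\alpha(a)$ restricts to zero in $\bar H^2(\Delta,\Z/n')$. Then it pulls back to zero in $\bar H^2(\Gamma_0,\Z/n')$. By naturality of \eqref{eq-hill}, $\beta_a$ vanishes on $\hat\Gamma_0$. Lemma~\ref{lem-dynkin} gives $\sum d\,a_p\,e(V_p)=0$, and Theorem~\ref{thm-survival} gives $16d\,a=0$. That is, $a\in n\cA''$.

The image of $\cA''$ in $\bar H^2(\Delta,\Z/n')$ is therefore a finite abelian group having $(\Zn)^r$ as a quotient, and hence as a subgroup. By \eqref{eq-torsion} this subgroup lies in $\bar H^2(\Delta,\Zn)$. Its elements are restrictions of $\Sigma$-invariant classes, so they are fixed by the commensurator of $\Delta$ in $\Sigma$.
\end{proof}

\section{A lemma on configurations of hermitian spaces}\label{sec-config}

Fix $n\ge2$. Put $\zeta=e^{2\pi i/n}$ and $g=\mathrm{diag}(\zeta,1)\in\Un(2)$, and let $C$ be the cyclic group generated by $g$. For a $C$-space $Z$, write $Z_{hC}=Z\times_CEC$. Let $\xi$ be a generator of $H_2(C,\Zn)\cong\Zn$.

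\begin{lemma}\label{lem-config}
There exist
\begin{itemize}
\item a finite simplicial complex $T^+$ with an action of $C$, two fixed vertices $o_1,o_2$, and a subcomplex $T$ homeomorphic to $S^2$;
\item a finite-dimensional right $D$-vector space $M$ with a $D$-linear action of $C$, and an invariant hermitian form $\Phi^+$, possibly degenerate;
\item an $E$-subspace $W_\tau\subset M$ for each simplex $\tau$ of $T^+$,
\end{itemize}
with the following properties.
\begin{enumerate}
\item On $W_\tau$ the form $\Phi^+$ takes values in $E$ and is admissible. Moreover $gW_\tau=W_{g\tau}$, and $W_\tau\subset W_{\tau'}$ whenever $\tau\subset\tau'$.
\item Let $M_0$ be the $D$-span of the $W_\tau$ with $\tau$ in $T$. There is a surjective $D$-linear map $M_0\to V$ preserving the forms.
\item $W_{o_1}$ is the regular representation of $C$, and the $\zeta$-eigenline of $g$ in $W_{o_1}\otimes_E\C$ is negative. $W_{o_2}$ is the trivial representation of dimension $1$.
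\item Let $\xi_i\in H_2(T^+_{hC},\Zn)$ be the image of $\xi$ under the inclusion of $\{o_i\}_{hC}=BC$. Then $\xi_1-\xi_2$ is a multiple of the fundamental class $[T]$.
\end{enumerate}
\end{lemma}

The subcomplex $T$ is the part which lives in $V$; it is not stable under $C$. The rest of $T^+$ is there to connect $T$ to points with automorphisms of order $n$. The proof occupies this section.

\subsection{The complexes}
Let $\langle\,,\rangle$ be the standard hermitian form on $\C^2$. Identify $\mathbb P^1(\C)$ with the unit sphere $S^2$, so that unit vectors $u,u'$ at spherical distance $\phi$ satisfy $|\langle u,u'\rangle|=\cos(\phi/2)$. Then $g$ is a rotation of order $n$ with poles $o_1=[1:0]$ and $o_2=[0:1]$. By a \emph{cap} we mean a set
\[
 \{[u]:\|u\|=1,\ |\langle z,u\rangle|^2<1/8\},\qquad\|z\|=1.
\]
This is an open disc of radius $\arccos(3/4)<\pi/4$, centred at the line $z^\perp$. Let $\cU$ be the open cover of $S^2$ consisting of the two caps centred at the poles, and of all sets $U\setminus\{o_1,o_2\}$ with $U$ a cap. It is stable under $C$.

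Let $T$ be a regular icosahedral triangulation of $S^2$. Adjacent vertices have $\cos\phi=1/\sqrt5$, and distinct non-adjacent vertices have $\phi>\pi/2$. The circumradius $\phi_0$ of a face satisfies $\cos^2\phi_0=(1+2/\sqrt5)/3>9/16$. So each closed face lies in the cap with the same centre.

Place $T$ so that the poles are generic points very near the centres of two opposite faces. Then every closed face lies in a member of $\cU$. The twelve vertices have distinct latitudes, so the $C$-translates of the vertex set of $T$ are pairwise disjoint.

Let $T^\infty$ be the simplicial complex whose simplices are the non-empty sets of at most four points lying in a member of $\cU$. It contains $T$. Two distinct vertices of $T$ which lie in a common simplex of $T^\infty$ are adjacent in $T$, because caps have diameter less than $\pi/2$.

Let $Z$ be the $3$-skeleton of the complex of singular simplices of $S^2$ which lie in a member of $\cU$. It has the homology of $S^2$ in degrees at most $2$. After ordering the vertices of $T$ we may regard $T$ as a subcomplex of $Z$, and $[T]$ generates $H_2(Z,\Zn)$. Since $H_1(Z,\Zn)=0$, the sequence
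\[
 H_2(Z,\Zn)\to H_2(Z_{hC},\Zn)\to H_2(C,\Zn)
\]
is exact. So the relation in (4) holds in $Z_{hC}$.

Sending a singular simplex affinely onto the simplex spanned by its vertices gives an equivariant map $Z\to T^\infty$. Hence the relation holds in $T^\infty_{hC}$. Homology commutes with directed unions, so it holds for some finite $C$-stable subcomplex $T^+\subset T^\infty$ containing $T$, $o_1$ and $o_2$. We fix such a $T^+$. This proves (4).

\subsection{A model form over $\C$}
Choose a $C$-stable set $\Omega$ of unit vectors as follows. Above $o_1$ take the $n$ vectors $(\zeta^i,0)$. Above $o_2$ take $(0,1)$. Above each other vertex of $T^+$ take one vector; this can be done equivariantly, since $C$ permutes these vertices freely. Let $\Omega_\tau$ be the part of $\Omega$ above the vertices of $\tau$, and $\Omega_0$ the part above the vertices of $T$.

Put
\[
 c=\tfrac32\big(1-1/\sqrt5\big)=0.829\ldots,\qquad\text{so that }\tfrac12<c<1.
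\]
On the space $\C^\Omega$ with basis $(f_u)$, define a $C$-invariant hermitian form
\[
 h^0(f_u,f_{u'})=c\,\delta_{uu'}-\langle u,u'\rangle.
\]
Thus $h^0(f,f)=c\|f\|^2-\|\pi f\|^2$, where $\pi:\C^\Omega\to\C^2$ sends $f_u$ to $u$.

We claim that $h^0$ has signature $(|\Omega_\tau|-1,1)$ on $\C^{\Omega_\tau}$, for every simplex $\tau$. Take a member of $\cU$ containing $\tau$, and let $z$ define its cap. If $\tau$ contains a pole, then $z$ is orthogonal to all the vectors above that pole. So in every case
\[
 \sum_{u\in\Omega_\tau}|\langle z,u\rangle|^2<\tfrac12.
\]
If $f\in\C^{\Omega_\tau}$ and $\pi f\in\C z$, then $\|\pi f\|^2=|\langle z,\pi f\rangle|^2\le\frac12\|f\|^2$. Hence $h^0$ is positive definite on a subspace of codimension at most $1$. As $h^0(f_u,f_u)=c-1<0$, the claim follows.

The $\zeta$-eigenvector $\sum_i\zeta^{-i}f_{(\zeta^i,0)}$ of $g$ has norm $cn-n^2<0$.

\subsection{The icosahedron in $V$}

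\begin{lemma}\label{lem-icosahedron}
There are vectors $v_u\in V$, for $u\in\Omega_0$, such that $\Phi(v_u,v_{u'})$ lies in $E$ and is as close as we wish to $h^0(f_u,f_{u'})$, whenever $u$ and $u'$ are equal or adjacent.
\end{lemma}

\begin{proof}
Write $D=E\oplus jE$, where $j\lambda=\bar\lambda j$ for $\lambda\in E$, and write $\Phi=h+j\omega$. Then $h$ is hermitian over $E$, the form $\omega$ is $E$-bilinear and alternating, and $h(vj,v')=-j^2\omega(v,v')$.

On $V_\C=V\otimes_E\C=V\otimes_k\R$, right multiplication by $j/|j|$ is an antilinear map $J_V$ with $J_V^2=-1$ and $h(J_Vv,J_Vv')=\overline{h(v,v')}$. Such a structure is determined up to isomorphism by its signature. So we may take
\[
 V_\C=\Sym^3\C^2\oplus\C^2,\qquad h=\langle\,,\rangle\oplus(-\langle\,,\rangle),\qquad J_V=J^{\otimes3}\oplus(-J),
\]
where $\Sym^3\C^2\subset(\C^2)^{\otimes3}$ and $J(z_1,z_2)=(-\bar z_2,\bar z_1)$. The condition $\omega(v,v')=0$ reads $h(J_Vv,v')=0$.

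\emph{Step 1: a solution over $\C$.} For a unit vector $u$ and $t\in\R$, put
\[
 w(u)=\tfrac1{\sqrt3}\big(Ju\otimes u\otimes u+u\otimes Ju\otimes u+u\otimes u\otimes Ju\big),\qquad v(u,t)=(w(u),tu).
\]
Let $a=\langle u,u'\rangle$ and $b=\langle Ju,u'\rangle$. Then $\langle Ju,Ju'\rangle=\bar a$, $\langle u,Ju'\rangle=-\bar b$ and $|a|^2+|b|^2=1$. Expanding, we find
\[
 \langle w(u),w(u')\rangle=a(1-3|b|^2),\qquad\langle J^{\otimes3}w(u),w(u')\rangle=b(3|b|^2-2).
\]
For adjacent $u,u'\in\Omega_0$ we have $3|b|^2=c$, and therefore
\begin{equation}\label{eq-pairings}
\begin{aligned}
 h\big(v(u,t),v(u',t')\big)&=a(1-c-tt'),\\
 h\big(J_Vv(u,t),v(u',t')\big)&=b(tt'+c-2).
\end{aligned}
\end{equation}
Put $t_0=\sqrt{2-c}$ and $v^0_u=v(u,t_0)$. Then $h(v_u^0,v_u^0)=1-t_0^2=c-1$. For adjacent vertices, $h(v_u^0,v_{u'}^0)=-a$ and $\omega(v_u^0,v_{u'}^0)=0$. These are the required values.

\emph{Step 2: general position.} The vectors $v^0_{u'}$ at any four neighbours of a vertex $u$ are linearly independent. To see this, lift the rotation through $2\pi/5$ about $[u]$ to an element of $\SU(2)$, with eigenvalues $\eta^{\pm1}$ on $u$ and $Ju$, where $\eta=e^{\pi i/5}$. Up to scalars it permutes the vectors at the five neighbours cyclically. Its eigenvalues on $V_\C$ are $\eta^{-3},\eta^{-1},\eta,\eta^3$. The vector $v_{u'}^0$ has a non-zero component in each of the four eigenspaces. For $\eta^{\pm1}$ this is because $ab\ne0$, and for $\eta^{\pm3}$ it is because
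\[
 \langle u^{\otimes3},w(u')\rangle=-\sqrt3\,a^2\bar b,\qquad\langle(Ju)^{\otimes3},w(u')\rangle=\sqrt3\,\bar ab^2.
\]
Independence now follows from the Vandermonde determinant.

Next we arrange that at one vertex all five neighbours are independent. Put $t_1=(1-c)/t_0$ and $z_u=v(u,t_1)$. By \eqref{eq-pairings}, adjacent vertices satisfy
\[
 h(z_u,v_{u'}^0)=0,\qquad h(J_Vz_u,z_{u'})=b(t_1^2-t_0^2)\ne0.
\]
Fix adjacent vertices $u_1,u_2$, and replace $v_{u_1}^0$ by $v_{u_1}^0+\varepsilon J_Vz_{u_1}$, with $\varepsilon>0$ arbitrarily small. By the first identity, $\omega$ still vanishes on all adjacent pairs. Any four neighbours of a vertex remain independent. The new vector is not orthogonal to $z_{u_2}$, while the vectors at the other four neighbours of $u_2$ are. So the vectors at the five neighbours of $u_2$ are now independent.

\emph{Step 3: approximation over $E$.} List the vertices in order of decreasing graph distance from $u_2$. Every vertex except $u_2$ has at most four earlier neighbours. Thus at every vertex, the vectors at the earlier neighbours are independent.

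Choose the $v_u\in V$ in this order. At each stage $v_u$ must lie in the $E$-subspace which is $\omega$-orthogonal to the vectors already chosen at the earlier neighbours. The form $\omega$ is non-degenerate, so by independence the complexification of this subspace varies continuously with those vectors near the solution of Step 2. As $E$ is dense in $\C$, we can take $v_u$ arbitrarily close to $v_u^0$, provided the earlier approximations are close enough.
\end{proof}

\subsection{The form over $D$}
Let $M$ be the right $D$-vector space with basis $(f_u)_{u\in\Omega}$, permuted by $C$. Let $W_\tau$ be the $E$-span of the $f_u$ with $u\in\Omega_\tau$. We define $\Phi^+$ by giving its matrix.

On each of the disjoint blocks $g^i\Omega_0\times g^i\Omega_0$, put
\[
 \Phi^+(f_{g^iu},f_{g^iu'})=\Phi(v_u,v_{u'}),
\]
with $v_u$ as in Lemma~\ref{lem-icosahedron}. The remaining entries will lie in $E$. Subject to the matrix being hermitian and $C$-invariant, they range over a $k$-vector space. By weak approximation, choose them close to the entries of $h^0$ at $v_0$, and close to the entries of the identity matrix at the other infinite places.

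Two elements of $\Omega_\tau$ in the same block are equal or adjacent in that translate of $T$. So $\Phi^+$ takes values in $E$ on $W_\tau$. At $v_0$ its restriction to $W_\tau$ is close to $h^0$. There are finitely many simplices, so with good enough approximations it has the required signature for every $\tau$, and (3) holds.

In particular, the vectors $v_u$ at the vertices of a simplex of $T$ have an invertible Gram matrix, and so are independent over $D$. Their Gram matrix is then positive definite at the other real places. At such a place, $\Phi^+|_{W_\tau}$ is as close as we wish to a block diagonal matrix made up of such Gram matrices and of ones. Hence it is positive definite, and (1) holds.

Finally, $f_u\mapsto v_u$ defines a form-preserving map $M_0\to V$. It is surjective because the three vectors of a face form a basis of $V$. This proves (2), and completes the proof of Lemma~\ref{lem-config}.\qed

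\section{Proof of Theorem~\ref{thm-survival}}\label{sec-survival}

Fix a configuration as in Lemma~\ref{lem-config}. All homology and cohomology in this section has coefficients in $\Zn$.

\subsection{A diagram of ball quotients}
Write $G_\tau$ and $\B_\tau$ for the group and the ball attached to $W_\tau$. The Gram matrix of $W_\tau$ is invertible. So its $D$-span is $W_\tau\otimes_ED$, and $M$ is the direct sum of this span and its orthogonal complement. Letting $G_\tau$ act trivially on the complement embeds it in $\GL_\Q(M)$. These embeddings are compatible with inclusions of simplices, and $gG_\tau g^{-1}=G_{g\tau}$.

For $\tau$ in $T$ we obtain in the same way an embedding $\Un(W_\tau)\subset\Un(V)$. In this case $G_\tau$ preserves $M_0$, and the map $M_0\to V$ is equivariant. Moreover
\begin{equation}\label{eq-trivial}
 G_\tau\text{ acts trivially on }M/M_0\text{ and on }\ker(M_0\to V).
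\end{equation}
The first assertion holds because $W_\tau\subset M_0$, and the second because the kernel is orthogonal to $W_\tau$.

Choose a $C$-stable lattice $M_\Z\subset M$, and give $M_0$ and $V$ the induced lattices. Let $K\subset\GL(M_\Z\otimes\hat\Z)$ be the principal congruence subgroup of some level $\nu\ge3$; it is normalized by $C$. Put
\[
 K_\tau=K\cap G_\tau(\Af),\qquad\Gamma_\tau=K_\tau\cap G_\tau(\Q).
\]
The groups $\Gamma_\tau$ are torsion-free. As $\Gamma_0$ is a congruence subgroup, we may choose $\nu$ so that $\Gamma_\tau\subset\Gamma_0$ for all $\tau$ in $T$.

Let $X_\tau$ be the neutral component of $\Sh_{K_\tau}(G_\tau,\B_\tau)$, so that $X_\tau(\C)=\Gamma_\tau\backslash\B_\tau$. Let $F$ be a finite Galois extension of $\Q$ containing $E(\zeta)$, over which all these components are defined. We shall enlarge $F$ finitely many times, keeping it Galois.

Let $I$ be the category whose objects are the simplices of $T^+$, and whose morphisms $\tau\to\tau'$ are the elements $\gamma\in C$ with $\gamma\tau\subset\tau'$. Its classifying space $BI$ is naturally equivalent to $T^+_{hC}$. A morphism $\gamma$ induces the map $[L,a]\mapsto[\gamma L,\gamma a\gamma^{-1}]$ of Shimura varieties. By (S1), this makes $\tau\mapsto X_\tau$ a functor from $I$ to $F$-varieties. Let $Y^+$ be the associated simplicial scheme. Let $Y$ be the one associated with the poset of simplices of $T$. The space $Y(\C)$ is connected. By (D1), we may enlarge $F$ so that $\Gal_F$ acts trivially on $H^2(Y^+_{\bar F})$ and $H^2(Y_{\bar F})$.

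The balls $\B_\tau$ are contractible, so their homotopy colimit over $I$ is equivalent to $BI$. The projections $\B_\tau\to X_\tau(\C)$ therefore give a map, well defined up to homotopy,
\[
 \varphi:T^+_{hC}\to Y^+(\C).
\]
Its restriction to the sphere $T$ factors through $Y(\C)$.

For a prime $p\nmid\nu$, the quotient $(\Sh(G_\tau,\B_\tau)\times M_p)/K_\tau$ defines an \'etale local system on $X_\tau$ over $F$. Its complex points are $\Gamma_\tau\backslash(\B_\tau\times M_p)$. The maps
\[
 ([L,a],f)\mapsto([\gamma L,\gamma a\gamma^{-1}],\gamma f)
\]
assemble these into a local system $\cM_p$ on $Y^+$. In the same way, $V_p$ gives a local system $\cV_p$ on $Y$. If also $p\geq5$ and $p\equiv1\bmod n$, then \eqref{eq-trivial} and Lemma~\ref{lem-class}(2) give
\begin{equation}\label{eq-compare}
 e(\cM_p)|_Y=e(\cV_p).
\end{equation}

The principal $\Gamma_0$-bundles $\Gamma_\tau\backslash(\B_\tau\times\Gamma_0)$, for $\tau$ in $T$, glue to a bundle on $Y(\C)$. This defines a homomorphism
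\begin{equation}\label{eq-monodromy}
 \Lambda=\pi_1(Y(\C))\to\Gamma_0,
\end{equation}
and the monodromy of $\cV_p$ on $Y(\C)$ is the pullback of the representation $V_p$ of $\Gamma_0$. We do not need any Galois action on $\hat\Gamma_0$.

\subsection{The two CM points}
Let $L_1\in\B_{o_1}$ be the $\zeta$-eigenline of $g$, and let $L_2$ be the unique point of $\B_{o_2}$. Let $\cT_i$ be the centralizer of $g$ in $G_{o_i}$. The eigenvalues of $g$ on $W_{o_i}$ are distinct. So $\cT_i$ is a torus which splits over $F$, the group $\cT_i(\R)$ is compact, and $h_{L_i}$ factors through it. Let $\mu_i$ be the associated cocharacter.

The group $\cT_i(\Q)\cap K$ is finite and torsion-free, hence trivial. So $\cT_i(\Af)\cap K$ embeds as an open subgroup of finite index in $\cT_i(\Q)\backslash\cT_i(\Af)$. By (S2), after a last enlargement of $F$ there are homomorphisms
\[
 \kappa_i:\Gal_F\to\cT_i(\Af)\cap K,\qquad\sigma[L_i,1]=[L_i,\kappa_i(\sigma)].
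\]
In particular $L_i$ gives an $F$-point of $X_{o_i}$ fixed by $C$. This defines a morphism of simplicial schemes
\[
 \iota_i:BC\times\mathrm{Spec}\,F\to Y^+,
\]
which on complex points is the restriction of $\varphi$ to $\{o_i\}_{hC}$. The cohomology of its source is that of $\Gal_F\times C$. The local system $\iota_i^*\cM_p$ is the representation $M_p$, with $\Gal_F$ acting through $\kappa_i$ and $C$ acting in the given way.

Choose a basis of $M\otimes_\Q F$ consisting of eigenvectors for $\cT_i\times C$. On the $j$th basis vector, let $w_{ij}$ be the weight of $\mu_i$ and $\psi_{ij}$ the character of $C$. On $M\otimes_\Q\R$, the homomorphism $h_{L_i}$ acts non-trivially only on the quaternionic line spanned by $L_i$. As a real representation this is the sum of two copies of $L_i$, and $L_i\otimes_\R\C=L_i\oplus\bar L_i$. So the non-zero weights are $1$, occurring twice with the character of $C$ on $L_i$, and $-1$, occurring twice with the inverse character. If $\psi$ is the character with $\psi(g)=\zeta$, then
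\begin{equation}\label{eq-weights}
 \prod_j\psi_{1j}^{w_{1j}}=\psi^4,\qquad\prod_j\psi_{2j}^{w_{2j}}=1.
\end{equation}

Let $\cP$ be the set of primes $p\nmid6\nu$ which split completely in $F$, and for which both eigenbases are bases of $M_\Z\otimes\cO_{F_\gP}$ for every $\gP\mid p$. This set is infinite. Its members are congruent to $1$ modulo $n$ and split completely in $k$. For each $p\in\cP$ fix a prime $\gP\mid p$ of $F$, so that $F_\gP=\Q_p$. Reducing the eigenbasis modulo $\gP$ gives a decomposition
\[
 \iota_i^*\cM_p=\bigoplus_j\chi_{ijp}\otimes\psi_{ijp}.
\]
Here $\chi_{ijp}:\Gal_F\to\Fp^\times$ is a character, and $\psi_{ijp}$ is the reduction of $\psi_{ij}$. Write $\psi_p$ for the reduction of $\psi$. It is a faithful character of $C$, so $\langle y(\psi_p),\xi\rangle$ is a unit in $\Zn$.

Choose $t\in\cO_{F_\gP}^\times=\Z_p^\times$ whose reduction has logarithm $1$. Let $\sigma_p\in\Gal_F$ correspond to the id\`ele which is $t$ at $\gP$ and $1$ elsewhere. The norm in (S2) is then the element $\mu_i(t)$ of $\cT_i(\Q_p)$. It lies in $K$, so $\kappa_i(\sigma_p)=\mu_i(t)^{\pm1}$. Therefore
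\begin{equation}\label{eq-inertia}
 x(\chi_{ijp})(\sigma_p)=\pm w_{ij},\qquad x(\chi_{ijp'})(\sigma_p)=0\quad(p'\ne p),
\end{equation}
with a sign independent of $i$ and $j$.

\subsection{Completion of the proof}
For $a\in\bigoplus_{\cP}\Zn$, put
\[
 \beta_a=\sum_pa_p\,e(\cM_p)\ \in H^3(Y^+).
\]
Let $\cA$ be the group of those $a$ for which $\beta_a$ vanishes on $Y^+_{\bar F}$. It has finite index by (D1). For $a\in\cA$, (D2) provides a homomorphism
\[
 \theta(\beta_a):\Gal_F\to H^2(Y^+(\C)).
\]

We first evaluate it at the CM points. By Lemma~\ref{lem-class}(3),
\[
 \iota_i^*\beta_a=4\sum_pa_p\sum_j\big(x(\chi_{ijp})+x(\psi_{ijp})\big)\big(y(\chi_{ijp})+y(\psi_{ijp})\big).
\]
Since $C$ has order $n$, its periodic cochain complex with coefficients in $\Zn$ has zero differential. Hence $H^\bullet(\Gal_F\times C)=H^\bullet(\Gal_F)\otimes H^\bullet(C)$. Up to sign, $\theta(\iota_i^*\beta_a)$ is the component in $H^1(\Gal_F)\otimes H^2(C)$. Thus
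\[
 \big\langle\theta(\beta_a)(\sigma),\varphi_*\xi_i\big\rangle=\pm4\sum_pa_p\sum_jx(\chi_{ijp})(\sigma)\,\big\langle y(\psi_{ijp}),\xi\big\rangle.
\]
Take $\sigma=\sigma_p$. By \eqref{eq-weights}, \eqref{eq-inertia} and the additivity of $y$,
\begin{equation}\label{eq-value}
 \big\langle\theta(\beta_a)(\sigma_p),\varphi_*(\xi_1-\xi_2)\big\rangle=\pm16\,a_p\,\big\langle y(\psi_p),\xi\big\rangle.
\end{equation}

Now suppose that $a\in\cA$ and that $\sum a_p\,e(V_p)=0$ in $H^3(\hat\Gamma_0)$. Let $\Pi$ be the \'etale fundamental group of $Y$. The local systems $\cV_p$ are representations of $\Pi$. By \eqref{eq-compare}, the class $\beta_a|_Y$ is the image of $\beta'=\sum a_p\,e(\cV_p)\in H^3(\Pi)$. By \eqref{eq-monodromy}, the restriction of $\beta'$ to $\hat\Lambda$ is the pullback of $\sum a_p\,e(V_p)$ from $\hat\Gamma_0$, so it is zero.

The map $\varphi|_T$ factors through $Y(\C)$, so Lemma~\ref{lem-sphere} gives
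\[
 \big\langle\theta(\beta_a)(\sigma),\varphi_*[T]\big\rangle=0\qquad\text{for all }\sigma\in\Gal_F.
\]
By Lemma~\ref{lem-config}(4), the class $\xi_1-\xi_2$ is a multiple of $[T]$. Hence the left side of \eqref{eq-value} is zero. As $\langle y(\psi_p),\xi\rangle$ is a unit, we conclude that $16a_p=0$ for every $p\in\cP$. This proves Theorem~\ref{thm-survival}, and with it Theorems~\ref{thm-main}--\ref{thm-linear}.\qed

\begin{thebibliography}{99}

\bibitem{agol} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).

\bibitem{bhw} N. Bergeron, F. Haglund and D. T. Wise, \emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. London Math. Soc. 83 (2011).

\bibitem{borel-serre} A. Borel and J.-P. Serre, \emph{Cohomologie d'immeubles et de groupes $S$-arithm\'etiques}, Topology 15 (1976).

\bibitem{ct} J. A. Carlson and D. Toledo, \emph{Harmonic mappings of K\"ahler manifolds to locally symmetric spaces}, Publ. Math. IH\'ES 69 (1989).

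\bibitem{corlette} K. Corlette, \emph{Archimedean superrigidity and hyperbolic geometry}, Ann. of Math. 135 (1992).

\bibitem{deligne-travaux} P. Deligne, \emph{Travaux de Shimura}, S\'eminaire Bourbaki, expos\'e 389, 1971.

\bibitem{hodge3} P. Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44 (1974).

\bibitem{deligne-ext} P. Deligne, \emph{Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques}, C. R. Acad. Sci. Paris 287 (1978).

\bibitem{deligne-corvallis} P. Deligne, \emph{Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques}, Proc. Sympos. Pure Math. 33, part 2, 1979.

\bibitem{fgv} T. Feng, S. Galatius and A. Venkatesh, \emph{The Galois action on symplectic $K$-theory}, Invent. Math. 230 (2022); arXiv:2007.15078.

\bibitem{friedlander} E. M. Friedlander, \emph{\'Etale homotopy of simplicial schemes}, Ann. of Math. Studies 104, 1982.

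\bibitem{gs} M. Gromov and R. Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES 76 (1992).

\bibitem{hill} R. M. Hill, \emph{Non-residually finite extensions of arithmetic groups}, arXiv:1807.11449 (2018).

\bibitem{hill-picard} R. M. Hill, \emph{Residual finiteness and cuspidal cohomology of Picard modular surfaces}, arXiv:2609.07639 (2026).

\bibitem{milne} J. S. Milne, \emph{Introduction to Shimura varieties}, Clay Math. Proc. 4, 2005.

\bibitem{openai} OpenAI, \emph{A torsion-free hyperbolic group that is not residually finite}, preprint, September 2026, github.com/openai/math.

\bibitem{pappas} G. Pappas, \emph{Volume and symplectic structure for $\ell$-adic local systems}, Adv. Math. 387 (2021).

\bibitem{quillen} D. Quillen, \emph{On the cohomology and $K$-theory of the general linear groups over a finite field}, Ann. of Math. 96 (1972).

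\bibitem{sandhu-thom} H. Sandhu and A. Thom, \emph{An example of a non-sofic hyperbolic group}, arXiv:2610.24836 (2026).

\bibitem{sv} T. A. Springer and F. D. Veldkamp, \emph{Octonions, Jordan algebras and exceptional groups}, Springer, 2000.

\bibitem{steinberg} R. Steinberg, \emph{Generators, relations and coverings of algebraic groups II}, J. Algebra 71 (1981).

\bibitem{stover} M. Stover, \emph{Residual finiteness and discrete subgroups of Lie groups}, arXiv:2407.07680 (2024).

\bibitem{stover-toledo} M. Stover and D. Toledo, \emph{Residual finiteness for central extensions of arithmetic lattices in $\mathrm{PU}(n,1)$}, Michigan Math. J. 72 (2022).

\end{thebibliography}

\end{document}
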